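# Crossing the resonance web, with an application to asymptotically dense orbits of analytic Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider real-analytic perturbations of a quasi-convex integrable Hamiltonian with any number $n\ge3$ of degrees of freedom. For a generic perturbation and all small values of the parameter, we prove that the actions can follow any prescribed path on an energy level. This gives the global form of Arnold's instability conjecture in the quasi-convex analytic class. As an application, the KAM tori co-exist with an orbit which becomes dense in the energy surface as the parameter tends to zero.

**Contents.** 1. Overview. 2. Resonant polygons. 3. Quantitative weak KAM theory.

## 1 Overview

**1.1 A global instability theorem.** We study the Hamiltonians
$$H(I,\varphi;\mu)=H_0(I)+\mu P(I,\varphi),\qquad (I,\varphi)\in V\times\mathbb T^n,\quad n\ge3,$$
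where $V\subset\mathbb R^n$ is open and bounded, $\mathbb T=\mathbb R/\mathbb Z$, and $H_0$ is real-analytic. The perturbation ranges in a Banach space $\mathfrak B$. We assume:

- **(A₁)** $\omega:=\partial_IH_0$ does not vanish, and $\partial_I^2H_0$ is positive definite on $\omega^\perp$.
- **(A₂)** The norm of $\mathfrak B$ dominates the $C^3$ norm on compact sets. The *polynomials* (algebraic in $I$, trigonometric in $\varphi$) form a dense subspace, and $\|\cos2\pi l\cdot\varphi\|+\|\sin2\pi l\cdot\varphi\|\le Ce^{C|l|}$ for $l\in\mathbb Z^n$.

The main example is the following. Fix a closed polydisc $\mathbb D\supset V$ and $s>0$. Let $\mathfrak B$ consist of the real-analytic functions which are continuous on $\mathbb D\times\{|{\rm Im}\,\varphi|\le s\}$ and holomorphic inside, with the sup norm.

Fix an energy $E$ and put $\Sigma:=\{H_0=E\}$.

**Theorem 1.1.** *Assume (A₁) and (A₂). There is a residual set $\mathcal R\subset\mathfrak B$ with the following property. Let $P\in\mathcal R$, let $\Gamma:[0,1]\to\Sigma$ be any continuous path, and let $\rho>0$. Then there is $\mu_0>0$ such that, for every $0<\mu<\mu_0$, $H$ has an orbit of energy $E$ with*
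$$|I(t)-\Gamma(\varsigma(t))|<\rho\qquad(0\le t\le T)$$
*for some increasing homeomorphism $\varsigma:[0,T]\to[0,1]$.*

Some comments are in order.

(i) Arnold [1, 2] conjectured that, for a general perturbation and small $\mu$, orbits connect neighbourhoods of any two tori in one component of a level of $H_0$. For *smooth* convex systems, global results are due to Kaloshin and Zhang [17] and Cheng [10] in two and a half or three degrees of freedom (see also [18]), and to Cheng and Xue [11] for all $n$. Bernard, Kaloshin and Zhang [6] obtain a drift whose length depends on $P$. These results hold on cusp-residual sets, which need not contain all small $\mu$ for a given $P$. In the analytic class, genericity is proved for a priori chaotic systems in [15] and for a priori unstable systems in [9, 13]. Unstable analytic tori are constructed in [14]. We know of no global statement for generic analytic perturbations of $H_0(I)$.

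(ii) A prescribed path has to cross the strong resonances of $P$ and has to turn. We construct two explicit averaged systems which allow this in every dimension, and we insert them in $P$ by an arbitrarily small polynomial correction. As in Arnold's example [1], the correction at a strong resonance vanishes on its hyperbolic cylinder.

(iii) The variational mechanisms we use go back to Mather [20], Cheng and Yan [12] and Bernard [4]. The localization on cylinders follows [6], and jumps between cylinders appear in [17]. Our genericity argument quantifies the dimension count of Bernard and Contreras [5]. As in [15], localized perturbations are replaced by analytic approximations.

(iv) Pinzari and Liu [21] study the co-existence of maximal and whiskered tori in properly-degenerate systems $H_0(I)+\mu P(I,\varphi,p,q)$, and leave the question of Arnold instability aside. If $\partial_{(p,q)}P$ vanishes at $p=q=0$, their whiskered tori lie in the invariant manifold $\{p=q=0\}$. Restriction to this manifold is a continuous linear surjection onto $\mathfrak B$. Hence, under (A₁) and for $n\ge3$, Theorem 1.1 holds on it for generic such $P$. We make no claim about the Newtonian perturbation itself.

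**1.2 Application: co-existence of maximal tori and asymptotically dense orbits.** Let $\Sigma$ be compact and connected, and let $\mathcal E_\mu$ be the component of $\{H=E\}$ close to $\Sigma\times\mathbb T^n$. For analytic $P$, invariant tori fill $\mathcal E_\mu$ up to a relative measure $O(\sqrt\mu)$ [3]. Nevertheless, the quasi-ergodic hypothesis holds asymptotically.

**Theorem A.** *For every $P\in\mathcal R$ there is a function $\rho(\mu)$, tending to $0$ with $\mu$, such that for all small $\mu$ some orbit is $\rho(\mu)$-dense in $\mathcal E_\mu$.*

We obtain no rate for $\rho(\mu)$, and no dense orbit at fixed $\mu$.

The paper is organized as follows.

- In Sections 2.1 and 2.2 we state four propositions and deduce both theorems.
- In Section 2.3 we prove the two propositions on averaged systems.
- In Section 3 we prove the two which transfer the averaged picture to $H$.

## 2 Resonant polygons

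### 2.1 Charts and averaged systems

Put $d:=n-1$. A *chart* consists of a unimodular change of coordinates, after which $\varphi=(\theta,t)$ and $I=(p,I_n)$, and of a small ball $\mathcal V\subset\mathbb R^d$. We require that a piece of $\Sigma$, on which $\omega_n>0$, be a graph $I_n=-K_0(p)$ over a neighbourhood of $\overline{\mathcal V}$. By (A₁), $K_0''>0$. We fix a countable family of charts which, for each choice of coordinates, contains arbitrarily small charts around every point of $\Sigma$ with $\omega_n>0$.

Suppose $\mu\|P\|\le\mu_{\mathcal V}$, a small constant of the chart. Then $H=E$ is solved by $I_n=-K_0(p)-K_1(\theta,p,t)$, and the orbits, parametrized by $t$, are those of $K_0+K_1$. We extend $K_0$ to $\mathbb R^d$, with positive definite Hessian and quadratic at infinity, and we set
$$K:=K_0+\chi(p)K_1(\theta,p,t)+(1-\chi(p))K_1(\theta,p_0,t).$$
Here $\chi$ is a cut-off equal to $1$ on $\mathcal V$, and $p_0\in\mathcal V$.

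Let $L=L_P$ be the Lagrangian of $K$. Then $L_{vv}$ is bounded above and below, and $L_\theta,L_{\theta\theta},L_{\theta v}=O(\mu)$. In the sup norm, $L$ is a Lipschitz function of $\mu P$. For a potential $U=U(\varphi)$ we have, pointwise,
$$L_{P+U}=L_P-wU+O(U^2),\qquad \mu/C\le w\le C\mu,\tag{1}$$
with $w(\theta,v,t)$ Lipschitz.

A *pseudograph of class* $c$ is a set $\{H=E,\ t=0,\ p=c+du(\theta)\}$. Here $u$ is semiconcave on $\mathbb T^d$, $\theta$ ranges over its points of differentiability, and $c+du\in\mathcal V$.

Following [4], we say that $c$ *forces* $c'$ if the following holds. For each pseudograph of class $c$ there is one of class $c'$, every point of which is reached by an orbit segment that starts on the first pseudograph and keeps $p\in\mathcal V$. The class $c'$ may belong to another chart. A class is *free* if it has a neighbourhood in which any class forces any other.

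Let $\mu_k\to0$, $P_k\to P$ and $p_k\to p\in\mathcal V$. Put $\Omega_k:=K_0'(p_k)$, and let $I\in\Sigma$ lie over $p$. We call this an *averaging sequence* if each harmonic $l$ of $P(I,\cdot)$ satisfies
$$\text{either}\quad l\cdot(\Omega_k,1)=0\ \text{ for all }k,\qquad\text{or}\quad |l\cdot(\Omega_k,1)|/\sqrt{\mu_k}\to\infty .$$
Let $F(\theta)$ be the sum of the harmonics of the first kind, taken at $t=0$ and divided by $-\omega_n(I)$. We add a constant so that $\min F=0$. The *averaged Lagrangian* is
$$\mathcal L=\tfrac12|v|^2+F(\theta),\qquad |v|^2:=\langle K_0''(p)^{-1}v,v\rangle .$$
We use this metric to identify vectors and covectors.

**Definition 2.1.** A class $\bar c\in\mathbb R^d$ is *hyperbolic*, with energy $e$, if there is a smooth $S$ with $S-\bar c\cdot\theta$ periodic and
$$\widetilde{\mathcal L}:=\mathcal L+e-dS\cdot v\ge0,$$
such that all curves $\mathbb R\to\mathbb T^d$ along which $\widetilde{\mathcal L}$ vanishes run on one embedded circle $\mathcal C$, of primitive homology class $g$, and one of the following holds.

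- (a) $e>0$, and these curves are the time shifts of one periodic orbit, hyperbolic in its energy level.
- (b) $\bar c=0$, $e=0$, $S=0$. The function $F$ is invariant along $g$, and its Hessian is positive definite transversally to $\mathcal C=\{F=0\}$.

Let ${\rm dist}_e$ be the distance on $\mathbb R^d$ defined by $\sqrt{2(e+F)}\,|d\theta|$, for $e\ge0$. An orbit segment of energy $e$ is *calibrated* by a function if the increment of the function equals its length.

A *backward solution* of class $\bar c$ is a function $v$, 1-Lipschitz for ${\rm dist}_e$ and with $v-\bar c\cdot\theta$ periodic, such that every point is the end of a calibrated orbit defined on $(-\infty,0]$. *Forward solutions* are defined in the same way with $[0,\infty)$.

**Definition 2.2.** There is a *jump* from $\bar c^-$ to $\bar c^+$ at energy $e$ if there are disjoint closed flat $(d-1)$-discs $\Delta,\Delta'\subset\{e+F>0\}\subset\mathbb R^d$ with the following property. Let $v^-$ be any backward solution of class $\bar c^-$, and $v^+$ any forward solution of class $\bar c^+$. Then at every minimum point of
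$$v^-(z)+{\rm dist}_e(z,z')-v^+(z'),\qquad (z,z')\in\Delta\times\Delta',\tag{2}$$

- $z$ and $z'$ are interior points;
- the orbits arriving at $z$ calibrated by $v^-$, and those leaving $z$ calibrated by $-{\rm dist}_e(\cdot,z')$, all cross $\Delta$ transversally in the same direction;
- the same holds at $z'$, for the orbits arriving calibrated by ${\rm dist}_e(z,\cdot)$ and those leaving calibrated by $v^+$.

We say that $F$ *connects* $g^-$ to $g^+$ if, for every $R$, there are compact connected sets $\mathcal X^\pm$ of hyperbolic classes of kind (a) such that:

- $\mathcal X^\pm$ comes within $1/R$ of $\{sg^\pm:s\ge R\}$;
- there is a jump from a class of $\mathcal X^-$ to a class of $\mathcal X^+$ with the same energy.

This property is unchanged when $F$ is multiplied by a positive constant.

### 2.2 Existence of shadowing orbits

Theorem 1.1 relies on four propositions, which are proved later.

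**Proposition 2.1.** *There is a residual set $\mathcal R_0\subset\mathfrak B$ with the following property. Take an averaging sequence with $P_k\in\mathcal R_0$, and let $\bar c_k$ tend to a hyperbolic class. Assume $\Omega_k=0$ in case (a), and $\Omega_k\in\mathbb Rg$ in case (b). Then $c_k:=p_k+\sqrt{\mu_k}\,\bar c_k$ is free for large $k$.*

*If a second chart contains $I$, then for large $k$ the class $c_k$ forces a class of that chart, and the points of $\Sigma$ over the two classes are $O(\mu_k)$ apart.*

**Proposition 2.2.** *Take an averaging sequence with $P_k\in\mathcal R_0$ and $\Omega_k=0$. Let $\bar c^\pm$ be hyperbolic of kind (a), with the same energy, and assume there is a jump from $\bar c^-$ to $\bar c^+$. Then there are $\bar c_k^\pm\to\bar c^\pm$ such that $p_k+\sqrt{\mu_k}\,\bar c_k^-$ forces $p_k+\sqrt{\mu_k}\,\bar c_k^+$ for large $k$.*

For a primitive $g\in\mathbb Z^d$, put $y_i:=l_i\cdot\theta$, where $l_1,\dots,l_{d-1}$ is a basis of $g^\perp\cap\mathbb Z^d$. A *profile* of direction $g$ is a trigonometric polynomial $W(y)\ge0$ whose only zero on $\mathbb T^{d-1}$ is a non-degenerate minimum at $y=0$. An example is $\sum(1-\cos2\pi y_i)$. Profiles form a convex cone. In the next two statements the Euclidean metric is arbitrary.

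**Proposition 2.3 (turning).** *Let $g_1,g_2$ be primitive and not parallel. There is a trigonometric polynomial $F\ge0$ whose average along each $g_i$ is a profile, and which connects any of $\pm g_1,\pm g_2$ to any other.*

**Proposition 2.4 (crossing).** *Let $W$ be a profile of direction $g$. Let $q=l\cdot\theta-{\rm const}$, with $l\in\mathbb Z^d$ and $l\cdot g>0$. Let $F_0(q)\ge0$ be smooth and 1-periodic, vanishing exactly on $\mathbb Z$, with $F_0''(0)>0$. Let $b(q)$ be the multiple of $\sin^{2N}\pi q$ with mean one. If $N$ is large and then $\delta>0$ is small,*
$$F=F_0(q)+\delta\,b(q)W(y)$$
*connects $-g$ to $g$.*

**Proof of Theorem 1.1.** Fix $\Gamma$, $\rho$ and a polynomial $P_0$. We shall find a polynomial $P$ arbitrarily close to $P_0$, a neighbourhood $\mathcal O$ of $P$ and $\mu_0>0$, such that the required orbit exists for all perturbations in $\mathcal O\cap\mathcal R_0$ and all $\mu<\mu_0$.

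The union of these neighbourhoods is open and dense. The theorem follows by intersecting $\mathcal R_0$ with these unions, over rational $\rho$ and a countable dense set of paths.

*Step 1: the polygon.* Let $\mathcal S$ be a finite set of primitive vectors, no two parallel, whose multiples include the harmonics of $P_0$.

By (A₁), the map $I\mapsto\omega/|\omega|$ is a local diffeomorphism of $\Sigma$ to the sphere. So we can approximate $\Gamma$ by a polygon whose vertices have rational frequency directions, and along each side of which $\omega/|\omega|$ describes a short arc of a rational plane $\Pi$. For vertices in general position:

- the planes are distinct, and no three sides meet;
- no vector of $\mathcal S$ is resonant at a vertex, or at a point common to two sides;
- at any other point, at most one vector of $\mathcal S$ is resonant.

We call *nodes* the points common to two sides, and *walls* the points where a vector of $\mathcal S$ is resonant. These finitely many *special points* have rational frequency directions.

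At each special point we choose a chart in which the frequency is a positive multiple of $(0,\dots,0,1)$. A side through the point is then described by $K_0'(p)\in\mathbb Rg$, for a primitive $g$. Near every other point we choose a chart in which $\Pi$ is the $(\theta_1,t)$-plane.

*Step 2: the perturbation.* Add to $P_0$ small generic multiples of $\cos2\pi l\cdot\varphi$ and $\sin2\pi l\cdot\varphi$, for $l\in\mathcal S$. At each wall, the resonant part of $P_0$ is then a function of $l\cdot\varphi$ with a unique, non-degenerate maximum. We look for $P=P_0-\delta Q$, and prescribe the Fourier coefficients of $Q$ as follows.

- At a node, the resonant part of $Q$ is the function of Proposition 2.3. At a wall, it is $bW$, as in Proposition 2.4, with $g$ pointing in the direction of travel.
- Along a side, the harmonics orthogonal to $\Pi$ form a profile depending continuously on $I$. We obtain it by convex interpolation of finitely many profiles, including those already prescribed at the special points.
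- Only finitely many harmonics have been used. One which is not orthogonal to $\Pi$ is resonant at no more than one point of the side. If that point is not special, its coefficient there is zero.

Each coefficient is thus prescribed as a continuous function on a finite union of sides and points. We approximate it by a polynomial in $I$, keeping the exact values at the finitely many points mentioned. If the approximation is close enough, the approximate profiles still have a unique, non-degenerate minimum in $y$. Finally we take $\delta$ small.

Now let $p_k$ range on one side, with its distance from the special points much larger than $\sqrt{\mu_k}$, and let $P_k\to P$. Every convergent subsequence is an averaging sequence for which the class $0$ is hyperbolic of kind (b). If instead $p_k$ is a special point, the averaged potential connects the direction of the incoming half-side to that of the outgoing one, both directions pointing away from the point.

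*Step 3: the orbit.* If $\mathcal O$ and $\mu_0$ did not exist, there would be $\mu_k\to0$ and $P_k\to P$, with $P_k\in\mathcal R_0$, for which there is no shadowing orbit. Cut the polygon, at non-special points, into finitely many pieces. Each piece lies in a chart of Step 1 of diameter much smaller than $\rho$, and contains at most one special point $p_*$.

There are $\eta,R>0$ such that, for large $k$, every class within $\eta\sqrt{\mu_k}$ of the piece and at distance at least $R\sqrt{\mu_k}$ from $p_*$ is free. Otherwise, a subsequence with $\eta\to0$ and $R\to\infty$ would contradict Proposition 2.1.

In the variable $(c-p_*)/\sqrt{\mu_k}$, the two half-sides converge to rays $\mathbb R_+g^\pm$. Choose $\mathcal X^\pm$ as in Definition 2.2, reaching into the free regions just found. By Proposition 2.1 and compactness, a fixed neighbourhood of $\mathcal X^\pm$ corresponds to free classes for large $k$.

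In a connected set of free classes, any class forces any other. Together with Proposition 2.2, this shows that the classes within $\eta\sqrt{\mu_k}$ of the beginning of a piece force its end. The last assertion of Proposition 2.1 takes us to the next chart.

Start from the pseudograph $u=0$, and follow backwards any point of the last pseudograph. We obtain an orbit which runs through the charts in the given order. This is a contradiction. $\square$

**Proof of Theorem A.** Given $\rho$, choose a finite $\rho$-dense set of points of $\Sigma$ with non-resonant frequencies. Choose $T_*$ such that their linear flows are $\rho$-dense in $\mathbb T^n$ in time $T_*$. Apply Theorem 1.1 to a path through these points, with an accuracy much smaller than $\rho/T_*$. For small $\mu$, the orbit follows each of these linear flows for a time $T_*$, so it is $4\rho$-dense. $\square$

### 2.3 Proof of Propositions 2.3 and 2.4

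Limits of solutions are solutions, limits of minimum points of (2) are minimum points, and limits of calibrated segments are calibrated. Hence *the conditions of a jump, if satisfied by limiting data, are satisfied by nearby data*. We use this when $e\downarrow0$ and the classes converge, when $F$ varies in $C^2$ at fixed $e>0$, and when the middle term of (2) converges locally uniformly.

**Proof of Proposition 2.3.** Take profiles $W_1,W_2$ of directions $g_1,g_2$, and put $F=W_1W_2G$ with $G>0$. The averages of $F$ along $g_i$ are profiles whenever $G$ is a trigonometric polynomial.

For $\bar c=sg_i$ with $s\ne0$, take $S=\bar c\cdot\theta$ and $e=|\bar c|^2/2$. Then $\widetilde{\mathcal L}=\frac12|v-\bar c|^2+F$, which vanishes identically only along the uniform motion on the circle $\mathbb Rg_i$.

The transversal variational equation is $\ddot\xi=F''\xi$. The matrix $F''$ is non-negative, and positive definite except at finitely many points. So $\xi\cdot\dot\xi$ increases strictly over a period, which excludes multipliers of modulus one. All these classes are therefore hyperbolic. It remains to choose $G$ so that the jumps exist.

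We first use a smooth $G\ge0$. In a small box away from the two circles, take rescaled orthogonal coordinates $(x,y)\in\mathbb R\times\mathbb R^{d-1}$, with $|x|,|y|\le3$, and arrange that
$$F=f(x)+|y|^2 .$$
Here $f\ge0$ is even, very small, and positive exactly on $(-1,1)$. Let $G$ vanish exactly on two arcs, which prolong the two half-axes $\{|x|\ge1,\ y=0\}$ up to the circles. Then $\{F=0\}$ is connected in $\mathbb T^d$.

At $e=0$ and class $0$, both $v^-$ and $-v^+$ equal the distance from $\{F=0\}$, up to constants. Let $\Delta,\Delta'$ be small discs centred on the axis, in $\{x=-x_0\}$ and $\{x=x_0\}$, with $x_0$ small.

The three terms of (2) are bounded below by the lengths of the portions $[-1,-x_0]$, $[-x_0,x_0]$ and $[x_0,1]$ of the axis. Equality holds only at the centres of the discs, and only for paths running along the axis. So the conditions of a jump hold.

They persist for the classes $\pm\sqrt{2e}\,g_i/|g_i|$ at a small fixed $e>0$. They then persist when $G$ is replaced by a nearby positive trigonometric polynomial. $\square$

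**Proof of Proposition 2.4.** After multiplication by a constant, the Lagrangian in the coordinates $(q,y)$ is
$$\tfrac12\dot q^2+\tfrac12|\dot Y|^2+F_0(q)+\delta b(q)W(y),\qquad Y:=y-aq,$$
for some vector $a$ and some Euclidean norm. For $\varepsilon>0$ put
$$\nu(q):=\sqrt{2(\varepsilon+F_0(q))},\qquad T:=\int_0^1\frac{dq}\nu,\qquad \Lambda:=\sqrt{1+\varepsilon}.$$
Then $C^{-1}\Lambda\,{\rm dist}(q,\mathbb Z)\le\nu\le C\Lambda$. Take $J\in\mathbb R^{d-1}$ with $T|J|\le|a|+1$, so that $|J|\le C\Lambda$, and put $e:=\varepsilon+|J|^2/2$. All the estimates below are uniform in $\varepsilon\in(0,\infty)$ and in $J$.

*Step 1: two solutions of the Hamilton–Jacobi equation.* We solve $\frac12|\nabla S|^2=e+F$, with $\partial_qS>0$, in two ways:

- $S^-$ on $0\le q\le\frac23$, with $S^-=J\cdot Y$ at $q=0$;
- $S^+$ on $\frac13\le q\le1$, with $S^+=J\cdot Y$ at $q=1$.

Write the characteristics of $S^-$ as
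$$y=\xi+\sigma(q)+\eta(q),\qquad p_Y=J+\frac{q^4}{\Lambda}\zeta(q),\qquad \sigma(q):=\int_{1/2}^q\Big(a+\frac J\nu\Big),$$
with $\eta(0)=0$ and $\xi$ a parameter. Since $b\le Cq^4$, conservation of energy gives $p_q^2=\nu^2(1+\kappa)$, where $\kappa=O(q^2(\delta+|\zeta|)\Lambda^{-2})$ for $|\zeta|\le1$. Hamilton's equations become
$$\eta'=\frac{q^4\zeta}{\Lambda p_q}+\frac J\nu\big((1+\kappa)^{-1/2}-1\big),\qquad \zeta=\frac{\delta}{q^4}\int_0^q\frac{\Lambda b}{\nu}\,\frac{\nabla W(y)}{\sqrt{1+\kappa}} .$$

The first right-hand side is $O(q(\delta+|\zeta|)\Lambda^{-2})$. Its Lipschitz constant is $O(1)$ in $\zeta$ and $O(\delta)$ in $\eta$. Since $\Lambda b/\nu\le Cq^3$, the second has size and Lipschitz constant $O(\delta)$.

For small $\delta$ we thus have a contraction in the norm $\sup|\eta|+C\sup|\zeta|$. It gives $\eta=O(\delta\Lambda^{-2})$ and $\zeta=O(\delta)$, with the same bounds for the $\xi$-derivatives. Hence $\xi\mapsto y$ is a diffeomorphism and $S^-$ is smooth. We treat $S^+$ in the same way.

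On $q=\frac12$, the difference $S^--S^+$ is periodic in $y$ and equals $\int_0^1\nu+O(\delta/\Lambda)$. Moreover, in the $C^1$ norm,
$$\frac{\nu(1/2)}{\delta}\,\nabla_y(S^--S^+)=\int_0^1b\,\frac{\nu(1/2)}{\nu}\,\nabla W(y+\sigma)\,dq+O(\delta).$$
As $N\to\infty$, the weight concentrates at $q=\frac12$, where $\sigma$ vanishes, uniformly in $\varepsilon$ and $J$. So, for $N$ large and then $\delta$ small, the right-hand side is $C^1$-close to $\nabla W$.

Therefore $S^--S^+$ has on this section a unique minimum point $y_*$ modulo periods, and it is uniformly non-degenerate. Call $c_q$ the minimum value, and put $Z:=S^--S^+-c_q$.

*Step 2: closing the orbit.* The orbit over $y_*$ lies on the graphs of both $dS^-$ and $dS^+$. It has the same momentum at $q=0$ and at $q=1$, and
$$y(1)-y(0)=a+TJ+O(\delta\Lambda^{-2}).$$
The equation $y(1)=y(0)$ is thus a fixed point problem for $TJ$ in the ball of radius $|a|+1$, continuous in $\varepsilon$.

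Browder's theorem [8] states that the fixed points of a continuous family of self-maps of a ball, parametrized by a compact interval, contain a continuum joining the two ends. So over any $[\varepsilon_0,\varepsilon_1]$ there is such a continuum of solutions $(\varepsilon,J)$. To each solution we associate the class
$$\bar c:=c_q\,dq+J\cdot dY .$$

*Step 3: the class $\bar c$ is hyperbolic.* The function $Z$ is constant along the field $\nabla S^-+\nabla S^+$, so $Z\ge0$ on $\frac13\le q\le\frac23$. Take a non-increasing cut-off $\chi(q)$, passing from $1$ to $0$ inside this interval, with $\chi'(\frac12)<0$. Put
$$S:=\chi S^-+(1-\chi)(S^++c_q).$$
Then $S-c_qq-J\cdot Y$ extends to a smooth periodic function.

The vector $\nabla S$ is a convex combination of $\nabla S^\pm$, whose positive $q$-component is lowered by the small amount $|\chi'|Z$. Hence $\partial_qS>0$ and $\frac12|\nabla S|^2\le e+F$, strictly where $\chi'Z\neq0$. It follows that $\widetilde{\mathcal L}\ge0$.

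A curve along which $\widetilde{\mathcal L}$ vanishes follows $\nabla S$, and crosses $q=\frac12$ at $y_*$ modulo periods. Since $y:\mathbb Z^d\to\mathbb Z^{d-1}$ is onto, these curves form one periodic orbit on $\mathbb T^d$, of class $g$.

To see that it is hyperbolic, use $q$ as time. The reduced Hamiltonian $-\sqrt{2(e+F)-|p_Y|^2}$ is strictly convex in $p_Y$. On $\frac12\le q\le\frac32$, the solution $S^+$ continues as a translate of $S^-$. For a linearized solution $(\delta Y,\delta p)$ put $\pi:=\delta p-S^+_{YY}\delta Y$. Then $(\delta Y\cdot\pi)'$ is a positive definite form in $\pi$.

At $q=\frac32$, returning to the original reference function adds $Z_{YY}\delta Y\cdot\delta Y$ to $\delta Y\cdot\pi$. So the monodromy strictly increases this quadratic form on non-zero vectors, and has no multiplier of modulus one.

By time reversal, $-\bar c$ is hyperbolic too, with the same energy. The velocity corresponding to $\bar c$ is $(\dot q,\dot y)=(c_q,J+ac_q)$. As $\varepsilon\to\infty$ we have $\int_0^1\nu-1/T\to0$, so this velocity tends to $(\infty,0)$. Hence $\pm\bar c$ approach the rays $\pm\mathbb R_+g$, as required.

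*Step 4: the jump.* Let $\varepsilon\to0$. Then $T\to\infty$, so $J\to0$ and $e\to0$. At $e=0$, each hyperplane $q\in\mathbb Z$ has diameter zero. Let $\ell_0,\ell_1$ be the distances from $\{q=0\}$ and $\{q=1\}$, and let $\beta$ be the distance between these two hyperplanes.

The function $S$ is 1-Lipschitz for ${\rm dist}_e$, and it calibrates the periodic orbit. This gives $c_q\to\beta$, so $\bar c\to\beta\,dq$.

Along a subsequence, $S\to S_0$, with $S_0\le\ell_0$ and $\beta-S_0\le\ell_1$. Choose $q_0\in(0,\frac13)$ so small that $\ell_0<\ell_1$ near $\{q=q_0\}$. By Step 1, on $q_0/2\le q\le\frac23$ the field $\nabla S_0$ is Lipschitz and has positive $q$-component. On $q=\frac12$ we have $\frac12|\nabla S_0|^2<F$, except at one point modulo periods.

On $\{q=q_0\}$ the minimum of $\ell_0+\ell_1$ is $\beta$. At a minimum point, the shortest paths to the two hyperplanes, oriented from $q=0$ to $q=1$, are calibrated by $S_0$. So they follow $\nabla S_0$, and the upper one passes through the exceptional point. The minimum points are therefore isolated.

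Let $\Delta$ be a small disc in $\{q=q_0\}$ around one of them. Let $\Delta':=\Delta+j$, where $j$ is a period in the $y$-direction.

A backward solution of class $-\beta\,dq$ is constant on each hyperplane $q\in\mathbb Z$. It drops by at most $\beta$ from one to the next, hence by exactly $\beta$. For $0\le q\le1$, its calibrated half-orbits approach one of the two hyperplanes, so
$$v^-={\rm const}+\min(\beta+\ell_0,\ \ell_1)={\rm const}+\ell_1 .$$
Likewise $-v^+={\rm const}+\ell_1$ for the class $\beta\,dq$.

A path of bounded length with a large $y$-displacement comes close to $q\in\mathbb Z$. Hence ${\rm dist}_0(z,z'+j)\to\ell_0(z)+\ell_0(z')$ as $|j|\to\infty$, for $z,z'$ near $\Delta$. In this limit, (2) becomes
$$(\ell_0+\ell_1)(z)+(\ell_0+\ell_1)(z').$$
Its only minimum point is interior. The calibrated orbits have velocity $-\nabla S_0$ at $z$, and $+\nabla S_0$ at $z'$. So the conditions of a jump from $-\bar c$ to $\bar c$ hold, first for large $j$ at $e=0$, and then for all small $\varepsilon_0$. $\square$

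## 3 Quantitative weak KAM theory

### 3.1 Regular classes

We fix a chart and work on $\mathbb M$, which is $\mathbb T^d$ or a double cover of it. The *action* of a curve is $\int(L-c\cdot\dot\theta+\alpha(c))\,dt$. We write $A^N(\theta,\theta')$ for its minimum over the time interval $[0,N]$. The constant $\alpha(c)=K_0(c)+O(\mu)$ is the one for which the $A^N$ stay bounded. The *Peierls barrier* is $h:=\liminf_NA^N$.

We use the following standard facts [4, 19, 20].

- The $A^N$ are uniformly semiconcave. Minimizers are orbits, and their end momenta give supergradients. The function $h$ satisfies the triangle inequality, and $h(\theta,\theta)\ge0$. If $N_1$ and then $N_2$ are large, $\bar A:=\min_{N_1\le N\le N_2}A^N$ is uniformly close to $h$.
- A *backward solution* satisfies $u(\theta')=\min_\theta(u(\theta)+A^1(\theta,\theta'))$. These form a compact set modulo constants. They include $h(a,\cdot)$, and $\min_\theta(u_0(\theta)+h(\theta,\cdot))$ for any continuous $u_0$. *Forward solutions* are defined symmetrically, and include $-h(\cdot,a)$.
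- A curve is *calibrated* by $u$ if its action between integer times equals the increment of $u$. Let $\mathcal I(u)$ be the set of positions, at time $0$, of the orbits calibrated on $\mathbb R$. It is compact. At each time these orbits lie on a Lipschitz graph, so the time-one map induces a homeomorphism $f$ of $\mathcal I(u)$.
- If $u$ is a backward and $u^+$ a forward solution, each minimum point of $u-u^+$ lies in $\mathcal I(u)$, and its orbit is calibrated by both.
- The *Aubry set* $\mathcal A=\{a:h(a,a)=0\}$ is non-empty and lies in every $\mathcal I(u)$. It contains the limit points of calibrated half-orbits. The relation $h(a,a')+h(a',a)=0$ splits it into compact invariant *static classes*. One has $h(\theta,\theta')=\min_{a\in\mathcal A}(h(\theta,a)+h(a,\theta'))$, and the sum depends only on the class of $a$.
- Long curves of bounded action equidistribute, along subsequences, on measures carried by orbits which minimize on $\mathbb R$.

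Vary a minimizer linearly over a time $m\simeq\mu^{-1/2}$. The second variation is $O(1/m+\mu m)=O(\sqrt\mu)$. So minimal actions over times at least $m$ are $C\sqrt\mu$-semiconcave. Being periodic, they are also $C\sqrt\mu$-Lipschitz. Therefore
$$|p-c|\le C\sqrt\mu\quad\text{along every minimizer of duration at least }2\mu^{-1/2}.\tag{3}$$

Suppose that $f$ is minimal on some $\mathcal I(u)\subset\mathbb T^d$. Then $\mathcal I(u)=\mathcal A$ is a single static class. In this case we fix $a\in\mathcal A$ and put
$$u^-:=h(a,\cdot),\qquad u^+:=-h(\cdot,a),\qquad B:=u^--u^+\ge0 .$$

**Definition 3.1.** The class $c$ is *regular* if each $\mathcal I(u)\subset\mathbb T^d$ either lies in a simply connected open set or is a bi-Lipschitz circle, and if the following hold whenever it is a circle on which $f$ is minimal.

- (R1) In some double cover, $\mathcal A$ lifts to two invariant circles.
- (R2) A forward half-orbit calibrated by $u^+$ and starting near $\mathcal A$ converges, at a uniform exponential rate, to the orbit of a point $\pi^+\in\mathcal A$. This point depends continuously on the half-orbit. The same holds in the past, with $u^-$ and $\pi^-$.
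- (R3) If two such half-orbits have momenta $p^\pm$ over the same point $\theta$ near $\mathcal A$, then $B(\theta)\le C|p^+-p^-|^2$.

The constants here may depend on $\mu$.

**Proposition 3.1.** *In the setting of Proposition 2.1, and without assuming $P_k\in\mathcal R_0$, the class $c_k$ is regular for large $k$.*

**Proof.** It suffices to prove this along a subsequence of any given subsequence.

*Step 1: averaging.* Put $\theta=\bar\theta+\Omega_kt$, $p=p_k+\sqrt{\mu_k}J$ and $\tau=\sqrt{\mu_k}\,t$. Up to a constant, the Hamiltonian becomes
$$\tfrac12|J|^2-F(\bar\theta)+R_k(\bar\theta,\tau)+o(1),$$
where $o(1)$ refers to the $C^2$ norm in $(\bar\theta,J)$ on bounded sets. The terms $R_k$ are bounded in $C^3$ with respect to $\bar\theta$. Their integrals over bounded $\tau$-intervals tend to $0$ in $C^2$, as one sees by approximating $P(I,\cdot)$ with a trigonometric polynomial.

Bogoliubov's averaging theorem [7] states that uniformly bounded, uniformly Lipschitz vector fields whose time integrals converge have converging flows. We apply it also to the variational equations. Thus the flows converge in $C^1$, over bounded times, to the flow of $\mathcal L$. The actions of uniformly Lipschitz curves converge as well.

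*Step 2: localization.* By (3), orbits which minimize on $\mathbb R$ accumulate on minimizers of $\widetilde{\mathcal L}\ge0$. Such a limit has finite action, by comparison with a curve running on $\mathcal C$. So it approaches $\mathcal C$ in both time directions.

A curve can follow $\mathcal C$ for a long time $\tau_0$, and arrive at any prescribed point of $\mathcal C$, with action $O(1/\tau_0)$. Hence the limit has zero action and lies on $\mathcal C$. So, for large $k$, all orbits minimizing on $\mathbb R$ stay in a prescribed neighbourhood $O$ of the lift of $\mathcal C$ to phase space.

*Step 3: the longitudinal momentum.* Take coordinates $(x,y)$ in a tube around $\mathcal C=\{y=0\}$, such that $\dot x$ is constant on $\mathcal C$. Subtract the form $dS+\bar c_k-\bar c$ from the momentum $J$, and rescale and modify the solutions $u$ accordingly.

Since $\widetilde{\mathcal L}\ge0$ vanishes along $\mathcal C$, its Hessian there does not involve $\delta x$. Consider the variation
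$$s\,(1-|\tau|/\tau_0)\,\partial_x+(1-|\tau|)_+\,\zeta$$
of an orbit on $[-\tau_0,0]$ or $[0,\tau_0]$. Given $\kappa>0$, its second-order effect on the action is at most $\kappa s^2+C|\zeta|^2$. This holds provided $\tau_0$ is large, then $O$, $s$, $\zeta$ are small, and then $k$ is large.

Let $u$ be a backward solution. Let $(\theta,J)$ lie on an orbit calibrated on $\mathbb R$, and let a nearby point $(\theta',J')$ be the end of a calibrated half-orbit. With $\zeta=\theta'-\theta$ we obtain
$$u(\theta'+s\partial_x)\le u(\theta')+sJ_x'+\kappa s^2,\qquad u(\theta')\le u(\theta)+J\cdot\zeta+C|\zeta|^2,$$
$$u(\theta'+s\partial_x)\ge u(\theta)+J\cdot\zeta+sJ_x-\kappa s^2-C|\zeta|^2 .$$
Taking $s=\pm|\zeta|/\sqrt\kappa$ gives
$$|J_x-J_x'|\le C\sqrt\kappa\,|\theta-\theta'|.\tag{4}$$
The same holds for forward solutions.

*Step 4: the cylinder.* The lift of $\mathcal C$ lies in a two-dimensional normally hyperbolic annulus of the averaged flow. In case (a) the annulus is formed by the periodic orbits of nearby energies. In case (b) it is formed by the uniform motions along $\mathcal C$. Its tangent dynamics grows at most linearly. Since it is symplectic, $(x,J_x)$ are coordinates on it.

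Let $\Psi$ be the map over the integer time $\lceil\tau_1/\sqrt{\mu_k}\rceil$, with $\tau_1$ large. Along a subsequence it converges in $C^1$ to the averaged time-$\tau_1$ map, composed in case (b) with a translation along $g$. The persistence theorem [16] gives a locally invariant annulus $\mathcal N$, $C^1$-close to the unperturbed one, with these properties.

- The orbits which stay in $O$ for all time lie on $\mathcal N$.
- If the forward orbit of $z$ stays in $O$, then $z$ lies on the stable manifold of $\mathcal N$, and ${\rm dist}(\Psi^jz,\mathcal N)\le C\vartheta^j\,{\rm dist}(z,\mathcal N)$. The same holds in the past, with the unstable manifold. The two manifolds are transversal.
- $\vartheta\cdot{\rm Lip}(\Psi^{\pm1}|_{\mathcal N})<1$.

On $\mathcal N$, distances are bounded by $C(|\Delta x|+|\Delta J_x|)$. By (4) with $\kappa$ small, $x$ is bi-Lipschitz on $\mathcal I(u)$. If $x$ omits a value, $\mathcal I(u)$ lies in a simply connected part of the tube. Otherwise $\mathcal I(u)$ is a bi-Lipschitz circle. Since $d\ge2$, the tube lifts to two tubes in some double cover, which gives (R1).

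In the minimal case, let $\widetilde{\mathcal A}$ be the invariant circle in phase space. Let $z$ start a half-orbit as in (R2). The function $B$ does not increase along it, so it stays in $O$. Comparing $z$ with the point of $\widetilde{\mathcal A}$ having the same $x$, and using (4), we get
$${\rm dist}(z,\widetilde{\mathcal A})\le C\,{\rm dist}(z,\mathcal N).\tag{5}$$

Let $z_j\in\widetilde{\mathcal A}$ be nearest to $\Psi^jz$. Then $|z_{j+1}-\Psi z_j|\le C\vartheta^j$. So $\Psi^{-j}z_j$ converges, uniformly in $z$, and the orbit of the limit stays within $C\vartheta^j$ of $\Psi^jz$. The limit is the only point of $\widetilde{\mathcal A}$ with this property, so it is continuous in $z$. This is (R2).

Finally, $B\le C\,{\rm dist}(\cdot,\mathcal A)^2$ by semiconcavity, and ${\rm dist}(z,\mathcal N)\le C|p^+-p^-|$ by transversality. With (5), this gives (R3). $\square$

### 3.2 Construction of $\mathcal R_0$

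Put $m:=3d+1$ and $D:=4m+2$.

**Lemma 3.1.** *Let $Q$ be a subset of the unit ball of $\mathbb R^D$, let $\Xi\subset[-R,R]^m$, and let $0<\delta\le1\le R$. Given $\Phi:Q\times\Xi\to\mathbb R$, call $s\in Q$ singular if there are $\xi\in\Xi$ and $\mathsf g\in\mathbb R^D$, with $|\mathsf g|\le R$, such that for all $(s',\xi')$*
$$\Phi(s',\xi')\le\Phi(s,\xi)+\mathsf g\cdot(s'-s)-|s'-s|+R|s'-s|^2+R|\xi'-\xi|+\delta.\tag{6}$$
*Then the singular points have outer measure at most $C(R\delta)^D(R^2/\delta)^m$.*

**Proof.** Sort the singular points by a cell of diameter $1$ containing $\mathsf g-2Rs$, and by a cell of diameter $\delta/R$ containing $\xi$. There are at most $CR^D(R^2/\delta)^m$ groups. For two points of one group, adding their inequalities (6) gives
$$0\le(\mathsf g-\mathsf g')\cdot(s'-s)-2|s'-s|+2R|s'-s|^2+4\delta\le-|s'-s|+4\delta .$$
So each group has diameter at most $4\delta$. $\square$

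We view a curve in $\mathbb M$ also as a curve $(\theta(t),t)$ in $\mathbb T^n$. Finitely many curves are *separated* if each has a point of $\mathbb T^n$ outside the closure of the others.

Fix a countable family of smooth non-negative *bumps* on $\mathbb T^n$, containing functions positive at any given point and with arbitrarily small support. Below, $X_0$ and $X_1$ denote finite unions of closed rational balls of $\mathbb M$, and their indices are read modulo $2$.

For $T\in\mathbb N$, a curve on $[0,3T2^T]$ is *$T$-admissible* if it lies in $X_i$ at the times $3iT$ and $3iT+T$, for $0\le i<2^T$. An integral along such a curve is *normalized* when divided by $2^T$.

**Proposition 3.2.** *There is a residual set $\mathcal R_0$ such that neither of the following occurs for $P\in\mathcal R_0$, in any chart, for any $\mathbb M$, any $c$, and any $0<\mu\le\mu_{\mathcal V}/(\|P\|+4)$.*

- *(E1) A backward solution calibrates separated orbits $\gamma_0,\dots,\gamma_{2D}$ with $\sum_{i\in\mathbb Z}{\rm dist}(\gamma_j(i),\gamma_0(i))<\infty$ for all $j$.*
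- *(E2) There are bumps $b_1,\dots,b_{2D}$, sets $X_0,X_1$ and $r\in\mathbb N$ as follows. For all $T\ge r$ and all $j$, some $T$-admissible curve of speed at most $r$ has normalized action within $e^{-T/r}$ of the infimum over $T$-admissible curves, avoids the supports of $b_i$ for $i\ne j$, and has normalized integral of $b_j$ at least $1/r$.*

**Proof.** We split the exceptional $P$ into countably many sets, and show that each is nowhere dense. In one such set we fix the chart, $\mathbb M$, the integer part of $\|P\|$, integer bounds for $|c|$ and $1/\mu$, and the discrete data appearing below.

Let $e_1,\dots,e_{2D}$ be the basis vectors of $\mathbb R^D$ and their opposites. Put $G:=M\sum_je_jb_j$, with $M$ a large integer.

*Case (E2).* By (1), we can choose $M$ so that for each unit vector $s$, one of the curves has normalized $\int w\,s\cdot G\ge2$.

Let $G_T$ be the Fourier truncation of $G$ at order $\sqrt T$. Since $G$ is smooth, $T\sup|G-G_T|\to0$. By (A₂), $\|G_T\|\le Ce^{C\sqrt T}$.

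Suppose that our set is dense in a ball around $P$. Let $Q$ be the ball of radius $e^{-T^{2/3}}$. For large $T$, all the $P+s\cdot G_T$ with $s\in Q$ lie in the former ball. Let $\Phi(s,\xi)$, with $\xi=(\mu,c)$, be the infimum of the normalized $\int(L-c\cdot\dot\theta)$ over $T$-admissible curves, for the perturbation $P+s\cdot G_T$.

Given $s$, take an element of our set within $e^{-2T}$ of $P+s\cdot G_T$. Use its curves as competitors for $\Phi(s',\xi')$. By (1), this gives (6) with
$$\mathsf g=0,\qquad R=CT,\qquad \delta=2e^{-T/r}.$$
So all of $Q$ is singular. Lemma 3.1 yields
$$e^{-DT^{2/3}}\le CT^{D+2m}e^{-(D-m)T/r},$$
which is false for large $T$.

*Case (E1).* Choose $b_j$ meeting $\gamma_j$ and no other curve. By summability and the Lipschitz graph property, the differences
$$\int_{-N}^N\big[(wG)(\gamma_j)-(wG)(\gamma_0)\big]\,dt$$
are bounded by $C\|G\|_{C^1}$, uniformly in $N$. So we may replace $G$ by a fixed Fourier truncation and retain the following property: for every large $N$ and every unit vector $s$, one of these differences has scalar product at least $2$ with $s$.

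By summability again, for every large $T$ there is $N\in[T,2T]$ such that all the $\gamma_j(\pm N)$ are within $1/T$ of $\gamma_0(\pm N)$. We include the truncation and both thresholds among the discrete data.

Move the ends of $\gamma_j$ to those of $\gamma_0$, over unit time intervals. At these points $u$ agrees with its first-order Taylor polynomial up to a quadratic error. So the resulting curve has action within $CT^{-2}$ of the minimum between its ends.

Let $\Phi_N(s,\xi)$, with $\xi=(\mu,c,\theta,\theta')$, be the minimum of $\int_{-N}^N(L-c\cdot\dot\theta)$ from $\theta$ to $\theta'$, for the perturbation $P+s\cdot G$. Suppose that our set is dense near $P$. As before, every $s$ in a fixed small ball is singular for some $\Phi_N$ with $N\in[T,2T]$, now with
$$\mathsf g=-\int_{-N}^N(wG)(\gamma_0),\qquad R=CT,\qquad \delta=CT^{-2}.$$
By Lemma 3.1, that ball has measure at most $CT^{1-D+4m}=C/T$. This is false for large $T$. $\square$

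### 3.3 Heteroclinic orbits

From now on $P\in\mathcal R_0$, $\mu$ is as in Proposition 3.2, and $c$ is regular. In this subsection we suppose that some $\mathcal I(u)$ is a circle.

A homeomorphism of the circle is minimal, or has a wandering arc, or has finite order. Interior points of a wandering arc would give (E1), because the lengths of its images have finite sum. If $f$ had finite order, $2D$ of its periodic orbits would give (E2), with $X_0=X_1=\mathbb M$. So $f$ is minimal, and (R1)–(R3) hold.

**Lemma 3.2.** *There are $C,\lambda>0$ such that $A^N(\theta,\theta')\ge u^-(\theta')-u^+(\theta)-Ce^{-\lambda N}$ for all $\theta,\theta',N$.*

**Proof.** Along a minimizer with positions $\theta_0,\dots,\theta_{2r}$ at integer times, put
$$E_i^\pm:=A^1(\theta_i,\theta_{i+1})-u^\pm(\theta_{i+1})+u^\pm(\theta_i)\ge0,\qquad E_*:=\sum_i(E_i^++E_i^-).$$
Then $B(\theta_{i+1})-B(\theta_i)=E_i^+-E_i^-$.

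If $r$ is large and $E_*$ is small, compactness shows that $\theta_r$ is near $\mathcal A$. A non-negative semiconcave function bounds the squares of its supergradients. So the momentum $p$ at $\theta_r$ satisfies $|p-p^+|^2\le CE_{r-1}^+$ and $|p-p^-|^2\le CE_r^-$. By (R3), $B(\theta_r)\le CE_*$.

Hence $B(\theta_i)\le CE_*$ for all $i$. This is also trivially true when $E_*$ is not small. With $v:=\frac12(u^-+u^+)$ we get, for some $\kappa\in(0,\frac12)$,
$$A^{2r}(\theta,\theta')\ge v(\theta')-v(\theta)+\kappa\max(B(\theta),B(\theta')).$$

The operator $u\mapsto\min_\theta(u(\theta)+A^{2r}(\theta,\cdot))$ is monotone and concave, and it fixes $u^-$. Therefore, for $0\le s\le1$, it sends $u^--sB/2$ to a function at least $u^--(1-2\kappa)sB/2$. Iterating,
$$v(z)+A^N(z,\theta')\ge u^-(\theta')-Ce^{-2\lambda N}.$$
Symmetrically, $A^N(\theta,z)-v(z)\ge-u^+(\theta)-Ce^{-2\lambda N}$. Add the two inequalities at the midpoint of a minimizer. $\square$

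Pass to the double cover $\mathbb M$ of (R1). Denote its minimal actions and barrier by $\hat A^N$ and $\hat h$. Its Aubry set consists of the two circles $\mathcal A_0,\mathcal A_1$, each within one static class. Let $a_i\in\mathcal A_i$ be the lifts of $a$, and put
$$\beta:=\hat h(a_0,a_1)=\hat h(a_1,a_0),\qquad \mathcal K:=\{z:\hat h(a_0,z)+\hat h(z,a_1)=\beta\},\qquad \mathcal H:=\mathcal K\setminus(\mathcal A_0\cup\mathcal A_1).$$

Consider long minimizers from $a_0$ to $a_1$ whose actions tend to $\beta$. Their consecutive positions accumulate only on pairs $(z,fz)$ with $z\in\mathcal K$. Since the two circles are invariant and disjoint, $\mathcal H$ is not empty. For $z\in\mathcal H$ we have $0<\hat h(z,z)\le2\beta$, so $\beta>0$.

The barrier $h$ is the minimum of $\hat h$ over the lifts. So we can choose neighbourhoods $X_i$ of $\mathcal A_i$, from the countable family of Section 3.2, on which
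$$\hat h(a_i,z)=h(a,z),\qquad \hat h(z,a_i)=h(z,a).\tag{7}$$

Put $B_i(z):=\hat h(a_i,z)+\hat h(z,a_i)$. Along the orbits in $\mathcal K$, $B_0$ does not decrease and $B_1$ does not increase. So the orbit $\gamma_z$ of a point $z\in\mathcal H$ goes from $\mathcal A_0$ to $\mathcal A_1$. By Dini's theorem, the convergence is uniform on compact subsets of $\mathcal H$. By (R2) it is exponential, with continuous asymptotic phases $\pi^\pm(z)$.

**Lemma 3.3.** *The set $\mathcal H$ contains no continuum other than a point.*

**Proof.** Finitely many distinct orbits in $\mathcal H$ are separated. Indeed, their images in $\mathbb T^n$ accumulate only on the orbits of $\mathcal A$. Two of them cannot share an arc, because the deck transformation exchanges $\mathcal A_0$ and $\mathcal A_1$.

Suppose that $\mathcal H$ contains a non-trivial continuum. Every such continuum meets infinitely many orbits. The phases $\pi^+$ and $\pi^-$ cannot both be constant on it, since that would give (E1).

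Each point of a non-trivial continuum lies in arbitrarily small non-trivial subcontinua. So there are a sign, say $-$, and points $z_1,\dots,z_{2D}$ on distinct orbits, each lying in arbitrarily small continua $K_j$ on which $\pi^-$ is not constant.

Choose bumps $b_j$, supported away from the orbits of $\mathcal A$, such that $b_j$ meets only the $j$-th orbit. Take $K_j$ so small that all its orbits meet $\{b_j>0\}$ and avoid the other supports.

The set $\pi^-(K_j)$ contains an arc. By minimality, every $f$-orbit in $\mathcal A_0$ enters it within a bounded number $i_0$ of steps. Given $x\in\mathcal A_0$, choose $0\le i\le i_0$ and $z\in K_j$ with $f^{2T+i}x=\pi^-(z)$. We build a block on $[0,3T]$:

- on $[0,T]$ it follows the orbit of $x$;
- on $[T+1,3T-1]$ it follows $\gamma_z(t-2T-i)$;
- at time $3T$ it ends at $f^{T-i}\pi^+(z)\in\mathcal A_1$.

We interpolate on the two remaining intervals, where the mismatches are $O(e^{-\lambda T})$. The pieces are calibrated by $\hat h(a_0,\cdot)$. So the action of the block is $\beta+O(e^{-\lambda T})$, plus the increment of $u^-$.

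Concatenate $2^T$ blocks, applying the deck transformation to every second one. We obtain a $T$-admissible curve of normalized action $\beta+O(e^{-\lambda T})$, after reducing $\lambda$. For the sign $+$, we build the blocks from the last to the first.

Conversely, let a $T$-admissible curve pass through $x_i,x_i'\in X_i$ at the times $3iT$ and $3iT+T$. By Lemma 3.2 and (7), its action between these times is at least
$$\hat h(x_i,a_i)+\hat h(a_i,x_i')-Ce^{-\lambda T}.$$
Moreover,
$$\hat h(a_i,x_i')+\hat A^{2T}(x_i',x_{i+1})+\hat h(x_{i+1},a_{i+1})\ge\beta .$$
So its normalized action is at least $\beta-Ce^{-\lambda T}$. Thus (E2) occurs, which is a contradiction. $\square$

Since $\mathcal H$ is locally compact, it therefore has arbitrarily small non-empty compact open subsets. So there is an open set $U$, contained in a small ball, such that
$$\emptyset\ne\overline U\cap\mathcal K\subset U\cap\mathcal H .\tag{8}$$

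### 3.4 Proof of Propositions 2.1 and 2.2

*Step 1: gates.* Let $c_0\in\mathcal V$ be regular, at distance more than $2C\sqrt\mu$ from $\partial\mathcal V$. Let $u$ be continuous on $\mathbb T^d$, and let $c,c'$ be close to $c_0$. We define a functional of $\theta,\theta'$ and of some intermediate points, which we call *anchors*. One anchor $z$ ranges in a compact set $\overline U$, near which a continuous lift $\tilde z\in\mathbb R^d$ is defined.

Suppose first that no $\mathcal I(v)$ is a circle. For each backward solution $v$, choose such a set with $U\supset\mathcal I(v)$. For every $\theta'$, the minimum points of $v+h(\cdot,\theta')$ lie in $\mathcal I(v)$. By compactness of the set of solutions, finitely many sets $U$ suffice, and outside $U$ the minimum is exceeded by a uniform amount. Take the set attached to $v=\min_\theta(u(\theta)+h(\theta,\cdot))$, and consider
$$u(\theta)+\bar A_c(\theta,z)+(c-c')\cdot\tilde z+\bar A_{c'}(z,\theta').\tag{9}$$

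Otherwise, take $U$ as in (8), and two further anchors $z_i\in X_i$. Consider
$$u(\theta)+\bar A_c(\theta,z_0)+\bar A_c^{\mathbb M}(z_0,z)+(c-c')\cdot\tilde z+\bar A_{c'}^{\mathbb M}(z,z_1)+\bar A_{c'}(z_1,\theta'),\tag{10}$$
where the two middle actions are computed on the cover. For $c=c'=c_0$, and with barriers in place of the $\bar A$, formula (7) turns this into $u(\theta)+h(\theta,a)+h(a,\theta')$ plus
$$\hat h(a_0,z_0)+\hat h(z_0,z)+\hat h(z,z_1)+\hat h(z_1,a_1).$$
The minimum of this sum is $\beta$, and it requires $z\in\overline U\cap\mathcal K$.

Write $\hat h(z_0,z)=\hat h(z_0,a_i)+\hat h(a_i,z)$. If $i=1$, the sum is at least $\beta+B_1(z)>\beta$. If $i=0$, it is at least $\beta+B_0(z_0)$. So $z_0\in\mathcal A_0$ at a minimum, and likewise $z_1\in\mathcal A_1$.

In both cases we conclude the following, if the $\bar A$ are close enough to the barriers and then $c,c'$ are close enough to $c_0$. There is $\kappa>0$, independent of $u$ and $\theta'$, such that *whenever the functional is within $\kappa$ of its minimum for given $\theta'$, all anchors are interior*. We call (9) or (10) a *gate*.

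Let $u$ be semiconcave, and let $u'(\theta')$ be the minimum of the gate. Then $u'$ is semiconcave. At interior anchors the momenta match, so a minimizing curve is an orbit. It starts with momentum $c+du(\theta)$. It ends with momentum $c'+du'(\theta')$, if the latter exists. By (3) it keeps $p\in\mathcal V$.

Hence $c$ forces $c'$. With Proposition 3.1, this proves the first assertion of Proposition 2.1.

*Step 2: legs of free duration.* We extend $h$ to real times, as the lower limit of the minimal actions from $(\theta,t)$ to $(\theta',t'+N)$. To replace such a term by a true orbit, we restrict a homology class. Bounding the duration instead would create boundary minima.

Let $\psi$ be an integer linear form in $\varphi$ which grows at a positive rate along all orbits minimizing on $\mathbb R$. Among curves of bounded action, the increment of $\psi$ then tends to infinity if and only if the duration does. This follows from the last fact quoted in Section 3.1 and from superlinearity.

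Follow a gate, with $c=c'$, by a leg of free duration which ends on a hypersurface of $\mathbb T^n$. Assume that $\psi$ vanishes on the loops of this hypersurface. Lift the whole curve to $\mathbb R^n$, starting from the anchor $\tilde z$. The lift of the hypersurface on which the curve ends is labelled, through $\psi$, by an integer. This label does not change under small variations. We require it to lie in $[N_1,N_2]$.

The displacement inside the gate is bounded when the action is. So the restricted minimum is attained. For $N_1$ and then $N_2$ large, it is uniformly close to the minimum computed with $h$ in place of the leg.

The minimum points accumulate on those of the latter problem, so their anchors are interior. The legs are orbits, and they converge to calibrated ones. By (3), they keep $p\in\mathcal V$. The same construction applies to a leg which precedes a gate.

*Step 3: change of chart.* Let $\psi$ be the time angle of the second chart, and let the hypersurface be $\{\psi=0\}$. The restricted minimum is a semiconcave function $u'$ of the endpoint.

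Where $u'$ is differentiable, the final action $(p,-K)$ of a minimizing orbit, restricted to the hypersurface, equals $c'+du'$. Here $c'$ is the restriction of $(c,-\alpha(c))$. So $c$ forces $c'$. Since $\alpha(c)=K_0(c)+O(\mu)$, Proposition 2.1 is proved.

*Step 4: the jump.* Now $p_k=p_*$ is constant. By Step 1 of Proposition 3.1, the functions
$$\bar c\mapsto\mu_k^{-1}\big(\alpha(p_*+\sqrt{\mu_k}\,\bar c)-\alpha(p_*)\big)$$
converge locally uniformly to the $\alpha$-function of $\mathcal L$. That function is convex, vanishes at $0$, and equals $e>0$ at $\bar c^\pm$. Moving along the two rays, we find $\bar c_k^\pm\to\bar c^\pm$ such that $c^\pm:=p_*+\sqrt{\mu_k}\,\bar c_k^\pm$ satisfy exactly
$$\alpha(c^-)=\alpha(c^+)=\alpha(p_*)+\mu_ke=:\alpha_* .$$
Both classes are regular for large $k$.

Given $u$, let $u_1$ be the output of a gate at $c^-$. Let $u_2(\theta')$ be the minimum, over $\theta$, $(z,t)\in\Delta\times\mathbb T$ and $(z',t')\in\Delta'\times\mathbb T$, of
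$$u_1(\theta)+h_{c^-}(\theta,0;z,t)+c^-\!\cdot z+\mathcal D(z,t;z',t')-c^+\!\cdot z'+h_{c^+}(z',t';\theta',0).\tag{11}$$
Here $\mathcal D$ is the minimum of $\int(L+\alpha_*)\,dt$ over curves in $\mathbb R^d$ from $z$ to $z'$, with end times $t,t'$ modulo $1$. Since $\alpha_*-\alpha(p_*)=\mu_ke$, it is attained, with a duration $O(\mu_k^{-1/2})$.

Minimize (11) over $\theta$, divide by $\sqrt{\mu_k}$ and subtract constants. By (3) and the convergence of the actions, the result converges along subsequences to an expression (2), uniformly in $t$ and $t'$. The minimizing and calibrated orbits converge in $C^1$ to calibrated orbits of the averaged system.

So Definition 2.2 applies for large $k$, for every $u$ and $\theta'$. The minimum points of (11) have $z$ and $z'$ interior, and the adjacent pieces cross each disc transversally in the same direction.

Fix such a $k$, and follow (11) by the gate at $c^+$ attached to $u_2$. Replace the two barriers by legs as in Step 2. Suitable forms $\psi$, independent of $t$, exist because the minimizers follow non-contractible periodic orbits of the averaged system. For suitable $N_1,N_2$, the minimizers of the whole functional have all anchors interior and still cross the discs as above.

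Every small variation of such a curve near a disc crosses that disc at a nearby point and time, so it is a competitor. The terms $c^\pm\cdot z$ cancel the boundary contributions, and the constant $\alpha_*$ is the same on all pieces. Hence the functional varies exactly as $\int L\,dt$ does, and the curve has no corner there.

The minimizers are therefore orbits. As in Step 1, $c^-$ forces $c^+$. This proves Proposition 2.2. $\square$

## References

[1] V. I. Arnold. Instability of dynamical systems with many degrees of freedom. *Dokl. Akad. Nauk SSSR* 156:9–12, 1964.

[2] V. I. Arnold. The stability problem and ergodic properties of classical dynamical systems. *Proc. Internat. Congr. Math.*, Moscow, 1966.

[3] V. I. Arnold, V. V. Kozlov and A. I. Neishtadt. *Mathematical Aspects of Classical and Celestial Mechanics*. Third edition, Springer, 2006.

[4] P. Bernard. The dynamics of pseudographs in convex Hamiltonian systems. *J. Amer. Math. Soc.* 21:615–669, 2008.

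[5] P. Bernard and G. Contreras. A generic property of families of Lagrangian systems. *Ann. of Math.* 167:1099–1108, 2008.

[6] P. Bernard, V. Kaloshin and K. Zhang. Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders. *Acta Math.* 217:1–79, 2016.

[7] N. N. Bogoliubov and Y. A. Mitropolsky. *Asymptotic Methods in the Theory of Non-linear Oscillations*. Gordon and Breach, 1961.

[8] F. E. Browder. On continuity of fixed points under deformations of continuous mappings. *Summa Brasil. Math.* 4:183–191, 1960.

[9] Q. Chen and R. de la Llave. Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems. arXiv:2103.03847.

[10] C.-Q. Cheng. Arnold diffusion in nearly integrable Hamiltonian systems. arXiv:1207.4016.

[11] C.-Q. Cheng and J. Xue. Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom. arXiv:1503.04153.

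[12] C.-Q. Cheng and J. Yan. Existence of diffusion orbits in a priori unstable Hamiltonian systems. *J. Differential Geom.* 67:457–517, 2004.

[13] A. Delshams and K. Zhang. Generic global diffusion for analytic uncoupled a priori unstable systems. arXiv:2412.11349.

[14] B. Fayad, J. Paradela, M. Saprykina and T. M. Seara. On the density of Lyapunov unstable elliptic equilibria. arXiv:2609.03722.

[15] V. Gelfreich and D. Turaev. Arnold diffusion in a priori chaotic symplectic maps. *Comm. Math. Phys.* 353:507–547, 2017.

[16] M. W. Hirsch, C. C. Pugh and M. Shub. *Invariant Manifolds*. Lecture Notes in Math. 583, Springer, 1977.

[17] V. Kaloshin and K. Zhang. *Arnold Diffusion for Smooth Systems of Two and a Half Degrees of Freedom*. Ann. of Math. Studies 208, Princeton, 2020.

[18] J.-P. Marco. Chains of compact cylinders for cusp-generic nearly integrable convex systems on $\mathbb A^3$. arXiv:1602.02399.

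[19] J. N. Mather. Action minimizing invariant measures for positive definite Lagrangian systems. *Math. Z.* 207:169–207, 1991.

[20] J. N. Mather. Variational construction of connecting orbits. *Ann. Inst. Fourier* 43:1349–1386, 1993.

[21] G. Pinzari and X. Liu. Quantitative KAM theory, with an application to the three-body problem. arXiv:2302.00279.
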